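\documentclass[british,a4paper]{amsart}
\usepackage{babel}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}

\newcommand{\p}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Gr}{\mathbb{G}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Zz}{\mathcal{Z}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\m}{\mathfrak{m}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{General projections with non-smoothable fibres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that $28$ is the least dimension in which a general linear projection
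of a smooth complex projective variety can have a non-smoothable fibre. Up to
dimension $27$, for every embedding and every dimension of the centre, each
multiple point locus has the expected dimension and its general point has a
reduced fibre. For projections of $n$-folds to $\p^{n+c}$ with a fixed $c\ge3$,
these statements hold for all varieties exactly when $n\le 7c+6$.
\end{abstract}

\maketitle

\section*{Introduction}

Let $X\subset\p^N$ be a smooth variety of dimension $n$ and let
$\pi:X\to\p^{n+c}$, $c\ge1$, be a general linear projection. Its \emph{$k$-fold
locus} $M_k$ is the set of points whose fibre has length at least $k$. In the
classical picture $M_k$ has dimension $n-(k-1)c$, and its general point is the
image of $k$ distinct points. If this is so for all $k$, every fibre is
\emph{smoothable}, that is, a flat limit of reduced schemes.

L.~Gruson and C.~Peskine \cite{GP} established this picture, in every dimension,
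when the centre is a point. For larger centres it is false in high dimension, by
examples of R.~Lazarsfeld \cite[Proposition~7.2.17]{La}: for $c=1$ and $n=56$
there can be fibres of length at least $70$ (see \cite{BE1}). The problem is
then to find the dimension in which it breaks down.

The following was known. By J.~Mather \cite{Ma}, $\pi$ is stable in the nice
range, which is $n<6c+9$ for $c\le3$ and $n<6c+8$ for $c\ge4$. Z.~Ran
\cite{R1,R2} obtained the expected dimension and the reducedness of the general
fibre of given length, for fibres of embedding dimension at most two; this covers
all fibres if $n<3c+9$. R.~Beheshti and D.~Eisenbud \cite{BE1} proved that the
length is at most $n/c+1$ for fibres in the linkage class of a complete
intersection; for $c=1$ this covers all fibres if $n\le19$. In this article we
find the exact dimension.

The material is arranged as follows. In Section~\ref{sec:1} we reduce the problem,
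for an arbitrary embedding, to a count of codimensions in a jet space. We follow
the infinitesimal method of \cite{Ma,BE1,BE2}, and add a substitution argument
which replaces the tangent spaces to the Hilbert scheme by actual dimensions. In
Section~\ref{sec:2} we treat the three kinds of germs which lie beyond the reach
of the known smoothability results, by linking them to schemes of length at most
seven. In Section~\ref{sec:3} we bound the codimension of the non-smoothable
germs. Section~\ref{sec:4} contains the examples and the proof of the main result:

\begin{thm}\label{thm:main}
Let $X\subset\p^N$ be a smooth projective variety of dimension $n$, let $c\ge1$
with $n+c<N$, and let $\pi:X\to\p^{n+c}$ be a general projection. If
$$
n\le\max\{27,\,7c+6\},
$$
then
\begin{enumerate}
\item\label{it:1} every fibre of $\pi$ is smoothable and has length at most
$n/c+1$;
\item\label{it:2} for every $k\ge1$, the locus $M_k$ is empty or of pure
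dimension $n-(k-1)c$, and the fibre over the general point of each of its
components consists of $k$ reduced points.
\end{enumerate}
Conversely, let $c\ge3$ and $n\ge7c+7$, and let $X$ be any smooth projective
$n$-fold, embedded by the complete linear system $|mA|$, with $A$ very ample and
$m\ge3$. Then $\pi$ has a non-smoothable fibre, and \eqref{it:2} fails for
some $k$.

In particular, the least dimension in which a non-smoothable fibre occurs is
$28$, and it is attained for $c=3$.
\end{thm}

The theorem is sharp when $c$ is left free, and for each fixed $c\ge3$. For the
fixed values $c=1$ and $c=2$ we do not claim that $27$ is the best bound, and
these two individual thresholds remain open.

\section{Notations, definitions and general results}\label{sec:1}

The ground field is $\C$, and we set $p:=n+c$. We write
$\OO:=\C\{x_1,\dotsc,x_n\}$, with maximal ideal $\m$. The length of $\OO/I$ is
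the \emph{colength} of $I$. We will use these facts about finite schemes.

\begin{enumerate}
\item[(F1)] A finite scheme is smoothable if and only if its connected components
are. A smoothable subscheme of a smooth variety can be smoothed inside it
\cite[Theorem~1.1]{BJ}. Hence smoothability is a closed condition in flat
families. Local complete intersections are smoothable.
\item[(F2)] Every scheme of length at most $7$ is smoothable \cite{CEVV}. The
scheme of length $8$ defined by seven general quadratic forms in four variables
is not \cite{IE,CEVV}.
\item[(F3)] For $j\le8$, the subschemes of length $j$ of $\C^r$ supported at the
origin form a family of dimension $(r-1)(j-1)$ \cite[Theorem~1.2]{JK}.
\item[(F4)] Let $I$ be an ideal of finite colength in a regular local ring of
dimension $r$. If $r\le2$, or if $r=3$ and $I$ has four generators, then $I$ is
in the linkage class of a complete intersection (see \cite[\S4]{BE1}).
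\end{enumerate}

For $\ell\ge1$, let $W_\ell\subset(\m/\m^{\ell+1})^p$ be the locally closed set
of the jets of those $f=(f_1,\dotsc,f_p)$ which generate an ideal $I$ of colength
$\ell$. Since $\m^\ell\subset I$, by Nakayama's lemma $I$ depends only on the jet
of $f$. The jets giving a fixed ideal $I$ form an open subset of
$(I/\m^{\ell+1})^p$, which has codimension $p(\ell-1)$.

\begin{df}
If $f\in\m^p$ generates an ideal of colength $\ell$, we denote by $\nu(f)$ the
least codimension in $(\m/\m^{\ell+1})^p$ of an irreducible component of $W_\ell$
containing the jet of $f$.
\end{df}

This number does not depend on the coordinates or on the choice of the $p$
generators. The next lemma says that the whole \emph{module} generated by the
tangent vectors to a family is controlled by $\nu$.

\begin{lem}\label{lem:sub}
Let $T\subset\C^d$ be a ball centred at $0$, and let $f(x,t)$, $t\in T$, be a
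holomorphic family of elements of $\m^p$ generating ideals of constant colength
$\ell$. Put $f_0:=f(\cdot,0)$, and let $I$ be the ideal it generates. Let
$K\subset\m^p$ be the $\OO$-submodule generated by $I^{\oplus p}$ and by the
vectors $\partial f/\partial t_j|_{t=0}$ and $x_b\,\partial f_0/\partial x_a$.
Then $\dim\m^p/K\ge\nu(f_0)$.
\end{lem}

\begin{proof}
Replace $f$ by the larger family $A\cdot f(Cx,t)$, where $A$ and $C$ are constant
matrices near the identity. We may then suppose that $K$ is generated by the
vectors $\partial f/\partial t_j|_{t=0}$ alone.

Let $B$ be the connected manifold of the polynomial maps $\tau:\C^n\to\C^d$ of
degree at most $\ell$ with $\tau(0)\in T$. We claim that
$f^\tau(x):=f(x,\tau(x))$ generates an ideal of colength $\ell$ for every
$\tau\in B$.

Let $R$ be the local ring of the zero scheme of $f(x,t)$ at $(0,\tau(0))$. It is
generated by $\ell$ elements as a module over $\OO_{T,\tau(0)}$, and all the
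nearby fibres have length $\ell$ at $x=0$. So $R$ is free of rank $\ell$, hence
Cohen--Macaulay, and $R_{\mathrm{red}}=\OO_{T,\tau(0)}$. The elements
$t_j-\tau_j(x)$ induce a regular system of parameters of $R_{\mathrm{red}}$.
Their colength in $R$ is therefore equal to their multiplicity, which is $\ell$
by the associativity formula. Since $R/(t-\tau(x))=\OO/(f^\tau)$, the claim
follows.

Thus $\tau\mapsto f^\tau$ is a holomorphic map from $B$ to $W_\ell$. As $B$ is a
connected manifold, the image lies in one irreducible component, which contains
the jet of $f_0$. The rank of the differential is everywhere at most the
dimension of this component. At $\tau=0$ the differential is
$\tau\mapsto\sum_j\tau_j(x)\,\partial f/\partial t_j|_{t=0}$, and its image is
$K/(\m^{\ell+1})^{\oplus p}$.
\end{proof}

Let $\Gr$ be the Grassmannian of the linear spaces $\Lambda\subset\p^N$ of
codimension $p$. A \emph{centre} is a linear space $\Sigma$ of codimension $p+1$.
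If $\Sigma\cap X=\emptyset$, the fibres of the projection from $\Sigma$ are the
finite schemes $X\cap\Lambda$ with $\Lambda\supset\Sigma$. We call an irreducible
locally closed subset $\Ss\subset\Gr$ \emph{filling} if the general centre is
contained in some member of $\Ss$. In this case, counting flags, we see that for
general $\Sigma$
\begin{equation}\label{eq:fill}
\dim\{\Lambda\in\Ss\mid\Lambda\supset\Sigma\}=p-\codim\Ss .
\end{equation}

\begin{thm}\label{thm:ineq}
Let $\Ss$ be filling, and suppose that $Z:=X\cap\Lambda$ is finite for the
general $\Lambda\in\Ss$. For such a $\Lambda$, let
$f^{(1)},\dotsc,f^{(s)}\in\m^p$ be the local equations of $Z$ in $X$ at its $s$
points. Then
$$
\sum_{i=1}^s\bigl(\nu(f^{(i)})+c\bigr)\le\codim\Ss\le p .
$$
\end{thm}

\begin{proof}
The second inequality follows from \eqref{eq:fill}. After shrinking $\Ss$, we may
suppose that it is smooth, that the points of $X\cap\Lambda$ are locally
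holomorphic functions of $\Lambda$, and that the length at each of them is
constant.

The variety $\Ff$ of the flags $\Sigma\subset\Lambda$ with $\Lambda\in\Ss$ is a
projective bundle over $\Ss$, and it dominates the Grassmannian of the centres.
Take a general flag. Then $\Sigma\cap X=\emptyset$, and the map from $\Ff$ to the
Grassmannian of the centres has surjective differential.

Choose coordinates $(z:y_1:\dotsb:y_p:w_1:\dotsb:w_{N-p})$ such that
$\Lambda=\{y=0\}$ and $\Sigma=\{z=y=0\}$. A nearby flag is given by
$$
\Lambda'=\{y=az+Bw\},\qquad
\Sigma'=\{z=\lambda\cdot w,\ y=Bw+a(\lambda\cdot w)\}.
$$
Setting $z=1$, we identify $T_\Lambda\Gr$ with the space of the affine maps
$a+Bw$ with values in $\C^p$. By the surjectivity of the differential, every
matrix $B$ is the linear part of some vector of $T_\Lambda\Ss$.

The next step is the argument of \cite[\S3]{BE1}, applied to a submodule as in
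\cite{BE2}. Let $Q$ be the quotient of $\OO_Z^p$ by the submodule generated by
the restrictions to $Z$ of the vectors of $T_\Lambda\Ss$. Let $V\subset Q$ be the
image of the constant vectors. By what we have just seen, $w_jV\subset V$ for all
$j$. The $w_j$ generate the algebra $\OO_Z$, so $V$ is a submodule, and therefore
$V=Q$. It follows that $T_\Lambda\Gr/T_\Lambda\Ss\to Q$ is surjective, whence
$$
\dim Q\le\codim\Ss .
$$

It remains to show that the summand $Q_i$ of $Q$ at the $i$-th point of $Z$ has
dimension at least $\nu(f^{(i)})+c$. Let $x$ be coordinates on $X$ centred at
that point, and let $t$ be coordinates on $\Ss$ centred at $\Lambda$. Let
$g(x,t)$ be the restriction to $X$ of $y-a(t)-B(t)w$, and let $x=\xi(t)$ be the
point of $X\cap\Lambda_t$ near $0$.

Lemma~\ref{lem:sub} applies to $f(x,t):=g(x+\xi(t),t)$ and gives a submodule $K$.
At $t=0$, the vector $\partial g/\partial t_j$ differs from
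$\partial f/\partial t_j$ by a linear combination of the
$\partial f_0/\partial x_a$. Hence $Q_i$ surjects onto the quotient of $\OO^p$ by
the submodule $K+\sum_a\C\,\partial f_0/\partial x_a$. We conclude that
$$
\dim Q_i\ge p+\dim\m^p/K-n\ge c+\nu(f^{(i)}).\qedhere
$$
\end{proof}

\section{Linkage of germs of corank three and four}\label{sec:2}

In this section $\OO_r:=\C\{x_1,\dotsc,x_r\}$, and $\m$ denotes its maximal
ideal. Every condition we impose on a tuple of germs depends on a finite jet, and
codimensions are computed in a jet space of sufficiently high order.

We begin with a standard application of the liaison theory of \cite{PS}.

\begin{lem}\label{lem:link}
Let $J\subset I\subsetneq\OO_r$, where $J$ is a complete intersection of finite
colength, and put $I':=J:I$. If $\OO_r/I'$ is zero or smoothable, then $\OO_r/I$
is smoothable.
\end{lem}

\begin{proof}
If $I'=\OO_r$, then $I=J$ and we apply (F1). Otherwise, let $\Zz'$ be a smoothing
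of $V(I')$ in $\C^r$, over a disc $\Delta$ with coordinate $t$. By flatness, the
$r$ generators of $J$ lift to elements $G_1,\dotsc,G_r$ of the ideal of $\Zz'$.

Take $H_1,\dotsc,H_r$ in this ideal whose Jacobian in $x$ does not vanish at any
point of $\Zz'_t$ for small $t\neq0$. Replace $G_i$ by $G_i+\alpha tH_i$, with
$\alpha$ a general constant; then the Jacobian of the $G_i$ has the same
property. Near the origin the $G_i$ define a finite flat family $\Cc$ of complete
intersections, with $\Cc_0=V(J)$. For $t\ne0$, the scheme $\Cc_t$ is reduced at
the points of $\Zz'_t$.

Let $\Zz\subset\Cc$ be defined by the ideal
$\Hom_{\OO_\Cc}(\OO_{\Zz'},\OO_\Cc)$. Since $\OO_\Cc$ is self-dual over
$\OO_\Delta$, the inclusion of this ideal is dual to the surjection
$\OO_\Cc\to\OO_{\Zz'}$ of free $\OO_\Delta$-modules. So $\Zz$ is flat, and its
formation commutes with the restriction to the fibres. Its special fibre is
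defined by $J:I'=I$. Its general fibre is $\Cc_t\setminus\Zz'_t$, a local
complete intersection. We conclude by (F1).
\end{proof}

Let $E\cong\p^{r-1}$ be the exceptional divisor of the blow-up of $\C^r$ at the
origin. An element of $\m^k$ gives a section of $\OO(-kE)$ near $E$.

\begin{lem}\label{lem:hor}
Let $Y$ be a subscheme of length $j$ of the blow-up, supported on $E$. The map
$\m^k\to H^0(\OO_Y(-kE))$ is surjective in the following cases:
\begin{enumerate}
\item\label{h:1} $j\le k+1$;
\item\label{h:2} $k=2$, $j\le5$, and no line of $E$ contains a subscheme of $Y$
of length $4$.
\end{enumerate}
\end{lem}

\begin{proof}
If $Y$ is not empty, the scheme $Y'$ residual to $E$ in $Y$ has length at most
$j-1$, and there is an exact sequence
$$
0\to\OO_{Y'}(-(k+1)E)\to\OO_Y(-kE)\to\OO_{Y\cap E}(k)\to0 .
$$
In both cases $Y\cap E$ imposes independent conditions on the forms of degree
$k$. Indeed, a scheme of length at most $2k+1$ does so unless it has a collinear
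subscheme of length $k+2$ \cite[Lemma~34]{BGI}. So it is enough that $\m^{k+1}$
surjects onto the sections of the first term. In case \eqref{h:1} this holds by
induction on $j$. In case \eqref{h:2} it follows from \eqref{h:1} with $k=3$.
\end{proof}

\begin{prop}\label{prop:three}
Let $(r,c)$ be one of $(3,2)$, $(4,1)$, $(4,2)$. The tuples
$g\in(\m^2)^{r+c}$ which define a finite non-smoothable scheme lie in a subset of
codimension at least $28-r(r+c)$.
\end{prop}

\begin{proof}
To each case we attach an integer $u$, given in the following table together with
the other numbers that we will need.
$$
\begin{array}{l|ccc}
(r,c)&(3,2)&(4,1)&(4,2)\\ \hline
u&4&3&1\\
28-r(r+c)&13&8&4\\
3(r+c)-2(r-2)&13&11&14\\
(c+1)(u+1)&15&8&6\\
2^r-\binom{r+2}{2}+r+c&3&6&7\\
2^{u-1}-u&4&1&0
\end{array}
$$
Let $g$ generate an ideal $I$ of finite colength $\ell$. Let $Y$ be the zero
scheme, in the blow-up, of the $g_i$ seen as sections of $\OO(-2E)$. It is
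supported on $E$.

\smallskip
\emph{Step 1: outside a subset of codimension at least $28-r(r+c)$, the scheme
$Y$ is finite of length $y\le u$.}

The lines of $E$ depend on $2(r-2)$ parameters, and each of them imposes three
conditions on each $g_i$. So the tuples for which $Y$ contains a line of $E$ have
codimension at least $3(r+c)-2(r-2)$.

Suppose that $Y$ contains no such line, and that it is infinite or of length
greater than $u$. Then it has a subscheme $Y_1$ of length $u+1\le5$. As $Y\cap E$
is cut out by quadrics, no line of $E$ contains a subscheme of $Y_1$ of length
$4$. By Lemma~\ref{lem:hor}\eqref{h:2}, $Y_1$ imposes $(r+c)(u+1)$ conditions on
$g$.

By (F3), a connected scheme of length $j\le5$ supported on $E$ depends on at most
$(r-1)+(r-1)(j-1)=(r-1)j$ parameters. So $Y_1$ depends on at most $(r-1)(u+1)$
parameters, and these tuples have codimension at least $(c+1)(u+1)$. The table
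now gives Step~1.

\smallskip
From now on $Y$ is finite of length $y\le u$, and we prove that $\OO_r/I$ is
smoothable. Let $J$ be generated by $r$ general linear combinations of the $g_i$.

\smallskip
\emph{Step 2: $J$ has colength at most $2^r+y+2^{u-1}-u$.}

Since $Y$ does not contain $E$, the $r$ generators of $J$ have multiplicity
exactly two. Since $\dim E=r-1$, their strict transforms have no common point on
$E\setminus Y$. At a point $P\in Y$ they generate a reduction of the ideal of
$Y$, so their intersection number at $P$ is the Samuel multiplicity $e_P$ of this
ideal. By the blow-up formula \cite[Theorem~12.4]{Fu}, the colength of $J$ is
$2^r+\sum_Pe_P$.

Let $j_P\le4$ be the length of $Y$ at $P$. After eliminating variables, the ideal
of $Y$ at $P$ is of one of four types:
\begin{itemize}
\item $(x_1^{j_P})$;
\item $(x_1,x_2)^2$, with $j_P=3$;
\item $(x_1,x_2)^3+(q_1,q_2)$, where $q_1,q_2$ are independent quadratic forms,
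with $j_P=4$;
\item $(x_1,x_2,x_3)^2$, with $j_P=4$.
\end{itemize}
It contains a complete intersection of colength $j_P$, $4$, $6$ or $8$,
respectively. Hence $e_P\le2^{j_P-1}$. As $\sum j_P=y\le u$, we obtain
$\sum(e_P-j_P)\le2^{u-1}-u$, which proves Step~2.

\smallskip
\emph{Step 3: $\ell\ge\binom{r+2}{2}+y-(r+c)$.}

The elements of $\m I$ lie in $\m^3$, and they vanish on $Y$ as sections of
$\OO(-3E)$. Since $y\le4$, Lemma~\ref{lem:hor}\eqref{h:1} gives
$\dim\m^3/\m I\ge y$. Moreover, $\dim\OO_r/\m^3=\binom{r+2}{2}$ and
$\dim I/\m I\le r+c$. This proves Step~3.

\smallskip
The colength of $J:I$ is the colength of $J$ minus $\ell$. By Steps 2 and 3 it is
at most the sum of the last two rows of the table, which is $7$ in all three
cases. By (F2) and Lemma~\ref{lem:link}, $\OO_r/I$ is smoothable.
\end{proof}

\section{The codimension of the non-smoothable germs}\label{sec:3}

We return to the notations of Section~\ref{sec:1}.

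\begin{thm}\label{thm:cod}
For every $\ell$, the jets in $W_\ell$ which define a non-smoothable scheme form
a subset of codimension at least $\max\{28,7c+7\}$ in $(\m/\m^{\ell+1})^p$.
\end{thm}

\begin{proof}
Suppose first that $c\ge3$, so that $7c+7\ge28$. By (F2), the ideal of a
non-smoothable scheme is contained in an ideal of colength $8$. Each such ideal
imposes $7p$ conditions on $f\in\m^p$, and by (F3) these ideals depend on
$7(n-1)$ parameters. So the codimension is at least $7p-7(n-1)=7c+7$.

Now let $c\le2$. The tuples $f$ of \emph{corank} $r$, that is, those whose
Jacobian at the origin has rank $n-r$, have codimension $r(r+c)$. This is at
least $30$ if $r\ge5$, so we may suppose $r\le4$.

Cover the tuples of corank $r$ by the open sets on which a given Jacobian minor
of order $n-r$ is not zero. On such a set, $n-r$ of the components of $f$ define
a smooth germ, parametrised by $r$ of the coordinates. Restricting the other
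components to it, we obtain a tuple $g$ of $r+c$ germs of order at least two in
$r$ variables, with $\OO/(f)\cong\OO_r/(g)$. If the first $n-r$ components are
fixed, the others vary in a linear space, and the map $f\mapsto g$ is linear and
surjective on jets. So a condition of codimension $b$ on $g$ is a condition of
codimension $r(r+c)+b$ on $f$.

If $r\le2$, or if $(r,c)=(3,1)$, the scheme is always smoothable, by (F4) and
Lemma~\ref{lem:link}. The three remaining cases are those of
Proposition~\ref{prop:three}.
\end{proof}

\begin{cor}\label{cor:nu}
Let $f\in\m^p$ generate an ideal of colength $\ell$, and suppose that
$\nu(f)\le\max\{27,7c+6\}$. Then $\OO/(f)$ is smoothable. Moreover,
$\nu(f)\ge c(\ell-1)$, and the inequality is strict if $\ell>1$.
\end{cor}

\begin{proof}
Let $W$ be a component of $W_\ell$ of codimension $\nu(f)$ containing the jet of
$f$. By Theorem~\ref{thm:cod}, the general member of $W$ defines a smoothable
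scheme. By (F1), all of its members do.

The inequality is trivial if $\ell=1$, so let $\ell>1$. Let $H$ be the image of
$W$ in the Hilbert scheme of $\C^n$. The translates of the members of $H$ form a
family of dimension $n+\dim H$ of non-reduced schemes. They lie in the smoothable
component, which has dimension $n\ell$ and whose general member is reduced. Hence
$\dim H\le n(\ell-1)-1$, and
$$
\nu(f)\ge p(\ell-1)-\dim H\ge c(\ell-1)+1.\qedhere
$$
\end{proof}

\section{Fibres of general projections}\label{sec:4}

We first construct the examples. The use of the ampleness of a jet bundle is
taken from Lazarsfeld's construction of points of high corank
\cite[Proposition~7.2.17]{La}.

\begin{prop}\label{prop:ex}
Let $c\ge3$ and $n\ge7c+7$, and let $X$ be embedded by $|mA|$, with $A$ very
ample and $m\ge3$. Then the general projection of $X$ to $\p^{p}$ has a fibre
with a non-smoothable connected component of length $8$.
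\end{prop}

\begin{proof}
Let $U$ be the set of the seven-dimensional spaces of quadratic forms in four
variables which generate all the cubic forms and define a non-smoothable scheme.
It is open and $\mathrm{GL}_4$-invariant. It is not empty, by (F2) and because
$(x_1,x_2)^2+(x_3,x_4)^2$ already contains all the cubic forms.

Let $\mathcal P$ be the bundle of $2$-jets of sections of $mA$. It is generated
by the jets of the global sections. It is also ample: it is a quotient of the
restriction of the bundle of $2$-jets of $\OO(m)$ on the projective space of
$|A|$, and the latter is a sum of copies of $\OO(m-2)$.

Let $D\subset\mathcal P^{\oplus(p+1)}$ consist of the jets of those tuples
$(s_0,\dotsc,s_p)$, not all vanishing at the given point, which satisfy two
conditions:
\begin{itemize}
\item the germ of $(s_0:\dotsb:s_p)$ has corank $4$;
\item the quadratic parts of the $4+c$ germs $g_i$, defined as in the proof of
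Theorem~\ref{thm:cod}, span a member of $U$.
\end{itemize}
For such a germ the ideal $(g)$ contains all the germs of order three, by
Nakayama's lemma. So the fibre is locally the scheme defined by that member
of~$U$.

The second condition prescribes the rank $7$ for a $(4+c)\times10$ matrix, and is
otherwise open. Hence $D$ has pure codimension
$$
4(4+c)+3(c-3)=7c+7 .
$$
Its closure $\overline D$ is a cone, and both $D$ and $\overline D$ are locally
trivial over $X$.

Let $X_0\subset X$ be a subvariety of dimension $7c+7$. The cone
$\overline D|_{X_0}$ has dimension equal to the rank of the ample bundle
$\mathcal P^{\oplus(p+1)}$. By the theorem of Fulton and Lazarsfeld \cite{FL},
such a cone has positive intersection number with the zero section, so it meets
every section. The jet of a general tuple of global sections does not meet
$\overline D\setminus D$ over $X_0$, since this set has codimension greater than
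$\dim X_0$. Therefore it meets $D$.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:main}}]
Suppose that $n\le\max\{27,7c+6\}$. Divide the set of the $\Lambda\in\Gr$ for
which $X\cap\Lambda$ is finite and non-empty into finitely many irreducible
locally closed strata, on each of which the length and the number of points of
$X\cap\Lambda$ are constant. A general centre is contained only in members of
filling strata, and \eqref{eq:fill} holds for each of these.

Let $\Ss$ be a filling stratum, and let $k$ be the corresponding length. For the
general member of $\Ss$, Theorem~\ref{thm:ineq} gives $\nu(f^{(i)})\le p-c=n$ for
every $i$. By Corollary~\ref{cor:nu} and (F1), $X\cap\Lambda$ is smoothable for
the general $\Lambda\in\Ss$, and hence for every $\Lambda\in\Ss$. The same
corollary gives
$$
ck\le\sum_i\bigl(\nu(f^{(i)})+c\bigr)\le\codim\Ss\le p,
$$
where the first inequality is strict if the members of $\Ss$ give non-reduced
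schemes. This proves \eqref{it:1}. By \eqref{eq:fill} it also proves the
following:
\begin{itemize}
\item[$(*)$] the points of $\p^p$ whose fibre has length $k$ form a set of
dimension at most $p-ck$, and those whose fibre is moreover non-reduced form a
set of smaller dimension.
\end{itemize}

We pass to the lower bound. Let $H_k$ be the smoothable component of the Hilbert
scheme of $k$ points of $X$; it has dimension $nk$. The set
$$
\Gamma_k:=\{(Z,y)\in H_k\times\p^p\mid Z\subset\pi^{-1}(y)\}
$$
is locally defined by $pk$ equations. So all its components have dimension at
least $nk+p-pk=p-ck$.

Let $y\in M_k$, and let its fibre $Z$ have length $k'\ge k$. By \eqref{it:1},
$(Z,y)\in\Gamma_{k'}$. The fibres near $y$ have length at most $k'$, so near
$(Z,y)$ the set $\Gamma_{k'}$ maps injectively to the locus of the fibres of
length exactly $k'$. By $(*)$, $y$ is a limit of points $y'$ whose fibre consists
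of $k'$ reduced points.

Choose $k$ points in the fibre of such a $y'$. They give a point of $\Gamma_k$,
near which the map $\Gamma_k\to M_k$ has finite fibres. So $y'$ lies on a
component of $M_k$ of dimension at least $p-ck$, and therefore so does $y$.
Together with $(*)$, applied to all the lengths from $k$ on, this shows that
$M_k$ has pure dimension $p-ck=n-(k-1)c$, and that the fibre over the general
point of each component is reduced of length $k$. This is \eqref{it:2}.

For the converse, Proposition~\ref{prop:ex} and (F1) give a non-smoothable fibre.
Let $k$ be its length. If \eqref{it:2} held for this $k$, the fibre would be a
flat limit of reduced fibres of length $k$, which is absurd.
\end{proof}

\begin{rmk}
The proof shows that, for $c\ge3$ and $n\le7c+6$, every connected component of
every fibre has length at most $7$. For $c=1,2$ this is no longer so. For
instance, five general quadratic forms in four variables define a scheme of
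length $10$, which has $\nu=20$ when $c=1$. It is because of such germs that
Section~\ref{sec:2} is needed.
\end{rmk}

\end{document}
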